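\documentclass[a4paper,11pt]{article}
\usepackage[margin=22mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Hol}{\mathcal{O}}
\newcommand{\St}{\mathsf{S}}
\newcommand*{\dd}{\mathop{}\!\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Div}{div}

\title{No finite time break-up for the capillary\\ Stokes flow of planar drops}
\author{Claude}
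\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-1.5cm}

\begin{abstract}
We prove that a simply connected planar drop moving by Stokes flow with surface tension cannot break up. At positive times, its Riemann map satisfies analytic bounds that depend only on the time and the area. Hence the only possible singularity is a collision of the boundary with itself from the outside. A drop of area $\pi R^2$ that has not collided by time $12R$ is convex from then on and becomes round exponentially fast. The proof combines the conservation laws of the flow with a contraction estimate for the hyperbolic metric of the drop.
\end{abstract}

{\small
\noindent\textbf{Keywords and phrases:} Stokes flow, surface tension, viscous sintering, pinch-off, hyperbolic metric, quadrature domain.

\noindent\textbf{MSC(2020):} 35R35 (primary); 76D07, 76D45, 35B44,\ 30F45 (secondary)
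}

\section{Introduction and main results}

Let $\Omega_0\subset\R^2$ be a \emph{drop}, by which we mean a bounded, simply connected domain with smooth boundary, and let $\pi R^2$ be its area. The \emph{capillary Stokes flow} starting from $\Omega_0$ is the family of drops $\Omega_t$ governed by
\begin{equation}\label{eq:flow}
\begin{aligned}
\Delta u&=\nabla p, &\quad \Div u&=0 &&\text{in }\Omega_t,\\
\St n&=-\kappa n, & V&=u\cdot n &&\text{on }\partial\Omega_t.
\end{aligned}
\end{equation}
Here $\St=\nabla u+\nabla u^{\top}-p\,\mathrm{Id}$ is the stress tensor, $n$ is the outer unit normal, $V$ is the normal velocity, and $\kappa$ is the curvature, which is positive for a disc. Viscosity and surface tension are normalized to one. The flow preserves the area and decreases the perimeter. The Stokes system determines $u$ only up to the velocity field of a rigid motion, so solutions are considered modulo time-dependent rigid motions.

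Problem \eqref{eq:flow} is the standard planar model of viscous sintering. Hopper \cite{Hop} rewrote it as an equation for the Riemann map and found exact solutions. Further solutions given by polynomial and rational maps, and the conserved quantities behind them, were studied by Richardson \cite{Ric}, Cummings--Howison--King \cite{CHK} and Crowdy--Tanveer \cite{CT}. See \cite{Cro} for the relation to quadrature domains and \cite{KO} for the relation to the L\"owner--Kufarev equation. For general initial data, short time existence is known from the works of Prokert \cite{Pro}, G\"unther--Prokert \cite{GP} and Solonnikov \cite{Sol}, and analyticity of the boundary is treated in \cite{Ant,EP}. Solutions that start near a disc exist for all times and converge exponentially \cite{Pro,GP,FR}. To our knowledge, the singularities of large solutions and their long time behavior have not been determined outside the special families above.

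The most prominent singularity of capillary flows is \emph{break-up}, where a neck of fluid shrinks to zero width in finite time. It is predicted for viscous threads under tension \cite{Pap}, and it is seen in computations even in the plane, for the Hele-Shaw problem \cite{Alm}. Eggers--Fontelos \cite{EF} argued that an isolated drop without inertia cannot break up, because no net force acts across its neck. Their analysis concerns axisymmetric drops in $\R^3$ and is asymptotic in nature.

In this article, we prove this principle for planar drops of arbitrary shape, and we obtain a complete alternative for their evolution.

\begin{theorem}\label{thm:intro}
Let $(\Omega_t)_{0\le t<T}$ be a maximal solution of \eqref{eq:flow} starting from a drop of area $\pi R^2$. Then one of the following holds.
\begin{enumerate}[(i)]
\item $T=\infty$. For $t\ge 12R$, the drop $\Omega_t$ is strictly convex and, with an absolute constant $C$,
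\[
\max_{\partial\Omega_t}|R\kappa-1|\le Ce^{-t/R}.
\]
\item $T<12R$, and the boundary collides with itself from the outside. More precisely, suitable Riemann maps $\D\to\Omega_t$, composed with rigid motions, extend holomorphically to a fixed neighborhood of $\overline\D$ and converge there as $t\to T$. The limit $f$ is injective on the open unit disc $\D$, so $f(\D)$ is a connected and simply connected domain. Its area is $\pi R^2$. The analytic curve $f|_{\partial\D}$ is regular and simple except for a finite, nonempty set of inward cusps and tangential double points.
\end{enumerate}
In particular, the drop does not break up and does not form a corner of interior angle less than $2\pi$.
\end{theorem}

No smallness, symmetry or slenderness is assumed, and the time $12R$ does not depend on the diameter, the perimeter or the curvature of $\Omega_0$. We do not exclude collisions. The equations do not couple two parts of the boundary across the exterior, so collisions are to be expected for drops with narrow gaps. Our estimates also hold for a variable surface tension that is bounded below, see Theorem~\ref{thm:main}. Thus Marangoni stresses cannot break the drop either. The three-dimensional problem is not addressed here, cf.\ Remark~\ref{rem:limits}.

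There are two obstacles to a large data theory for \eqref{eq:flow}. The flow is nonlocal and has no comparison principle. Moreover, it is of first order, so that the scale-invariant norm of the boundary is the Lipschitz norm. The perimeter is much weaker than this norm, and it does not detect the width of a neck.

We measure necks with the hyperbolic metric of the drop instead. For our purposes, a thin neck is a region across which hyperbolic distances are large. As is well known, the stress condition in \eqref{eq:flow} can be integrated along the boundary, which gives
\begin{equation}\label{eq:intro-F}
u=F+\tfrac12 n\quad\text{on }\partial\Omega_t
\end{equation}
with a function $F$ that is holomorphic in $\Omega_t$. The flow of $F$ is a family of conformal embeddings $X_t\colon\Omega_0\to\Omega_t$. The conservation laws of \cite{Hop,Ric,CHK,CT} then take the form
\begin{equation}\label{eq:intro-cons}
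\int_{\Omega_t}h\dd A=\int_{\Omega_0}h\circ X_t\dd A\qquad\text{for all holomorphic } h .
\end{equation}
By \eqref{eq:intro-F}, the boundary outruns the flow of $F$ with speed $\frac12$. Our main observation is that this forces the hyperbolic distance $d(t)$ between any two trajectories of $F$ to satisfy a superlinear differential inequality,
\begin{equation}\label{eq:intro-ode}
d'\le-\frac{d^{3/2}}{2\sqrt{\pi}R},\qquad\text{and hence}\qquad d(t)\le\frac{16\pi R^2}{t^2},
\end{equation}
see Theorem~\ref{thm:diam}. The initial distance has dropped out. Therefore, \eqref{eq:intro-cons} is a quadrature identity for $\Omega_t$ whose measure is supported in a hyperbolic ball of universal radius. In Lemma~\ref{lem:coeff}, we turn this into explicit bounds for all Taylor coefficients of the Riemann map. Theorem~\ref{thm:intro} follows from these bounds and Hurwitz's theorem.

\section{Preliminaries}

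\subsection{The holomorphic velocity and the conservation laws}

We identify $\R^2$ with $\CC$ and write $\partial=\frac12(\partial_1-i\partial_2)$, $\bar\partial=\frac12(\partial_1+i\partial_2)$. Lebesgue measure is denoted by $\dd A$ or $|\cdot|$. On the boundary of a drop $\Omega$, let $s$ be the arclength and $\tau$ the positively oriented unit tangent, so that $n=-i\tau$ and $\partial_s\tau=-\kappa n$. We write $\Hol(\overline\Omega)$ for the functions that are holomorphic in $\Omega$ and smooth on $\overline\Omega$, and we set $\D_\rho=\{|\zeta|<\rho\}$.

\begin{definition}\label{def:sol}
A \emph{Stokes flow with surface tension $\sigma\ge1$} is a smooth family of drops $(\Omega_t)_{0\le t<T}$, together with functions $u$, $p$ on $\overline{\Omega}_t$ and $\sigma\ge 1$ on $\partial\Omega_t$, jointly smooth in space and time, such that
\begin{equation}\label{eq:sigma}
\Delta u=\nabla p,\quad \Div u=0\quad\text{in }\Omega_t,\qquad
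\St n=\partial_s(\sigma\tau),\quad V=u\cdot n\quad\text{on }\partial\Omega_t .
\end{equation}
\end{definition}

For $\sigma\equiv1$, this is \eqref{eq:flow}. In all cases $|\Omega_t|=\pi R^2$ is constant. A solution of \eqref{eq:flow} is \emph{maximal} if it cannot be extended beyond $T$, even after composition with a smooth family of rigid motions. We need local well-posedness only at the very end, and in the following form.

\begin{proposition}[{\cite{GP}, see also \cite{EP}}]\label{prop:lwp}
For every drop $\Omega$, there is $t_*>0$ such that every drop in a $C^\infty$-neighborhood of $\Omega$ is the initial datum of a smooth solution of \eqref{eq:flow} on $[0,t_*]$. Smooth solutions are unique up to time-dependent rigid motions.
\end{proposition}

For the rest of this subsection and the next one, fix a Stokes flow with surface tension $\sigma\ge1$. The following two propositions restate the structure found in \cite{Hop,Ric,Ant,CHK,CT} without reference to a parametrization. We include their short proofs.

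\begin{proposition}\label{prop:F}
There are $F=F(\cdot,t)\in\Hol(\overline\Omega_t)$, jointly smooth in space and time, such that
\begin{equation}\label{eq:F}
u-F=\frac\sigma2\,n\quad\text{on }\partial\Omega_t
\end{equation}
and
\begin{equation}\label{eq:orth}
\int_{\Omega_t}(u-F)\,h'\dd A=0\qquad\text{for all }h\in\Hol(\overline\Omega_t).
\end{equation}
\end{proposition}

\begin{proof}
Let $\omega=\partial_1u_2-\partial_2u_1$. Since $\Div u=0$, we have $\partial u=i\omega/2$. The equation $\Delta u=\nabla p$ reads $2i\bar\partial\omega=2\bar\partial p$, so $G=\frac12(-p+i\omega)$ is holomorphic. The stress tensor acts on $\xi\in\CC$ by
\begin{equation}\label{eq:stress}
\St\xi=-p\,\xi+2\,\bar\partial u\;\bar\xi .
\end{equation}
Using $n=-i\tau$ and $\partial_su=\partial u\,\tau+\bar\partial u\,\bar\tau$, we find
\[
\St n=ip\tau+2i\,\bar\partial u\,\bar\tau=2i\,\partial_su+(ip+\omega)\tau=2i(\partial_su-G\tau).
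\]
As $\Omega_t$ is simply connected, $G$ has a primitive $F$, and \eqref{eq:sigma} gives $2i\,\partial_s(u-F)=\partial_s(\sigma\tau)$. The boundary is connected, so there is a unique choice of the additive constant in $F$ for which $u-F=\sigma\tau/(2i)=\sigma n/2$. This choice depends smoothly on $t$, and \eqref{eq:F} is proved.

Next, we test $\Div\St=0$ with a conformal vector field $v\in\Hol(\overline\Omega_t)$. By \eqref{eq:stress}, we have $\St:\nabla v=-2p\Re v'$. On the boundary, $\tau\cdot\partial_sv=\Re v'$. Hence
\[
-2\int_{\Omega_t}p\Re v'\dd A=\int_{\partial\Omega_t}\partial_s(\sigma\tau)\cdot v\dd s=-\int_{\partial\Omega_t}\sigma\Re v'\dd s .
\]
Choosing $v'=h$ and $v'=ih$, we obtain $\int_{\Omega_t}ph\dd A=\frac12\int_{\partial\Omega_t}\sigma h\dd s$. Since $\partial(u-F)=p/2$, integration by parts and \eqref{eq:F} yield
\[
\int_{\Omega_t}(u-F)h'\dd A=\frac12\int_{\partial\Omega_t}(u-F)\,h\,\bar n\dd s-\frac12\int_{\Omega_t}ph\dd A
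=\Big(\frac14-\frac14\Big)\int_{\partial\Omega_t}\sigma h\dd s=0 .\qedhere
\]
\end{proof}

By \eqref{eq:F}, we have $F\cdot n=V-\sigma/2<V$ on $\partial\Omega_t$. Thus the vector field $(F,1)$ points strictly into the space-time region occupied by the fluid along its lateral boundary. Consequently, the equation
\[
\partial_tX_{t_0,t}(x)=F(X_{t_0,t}(x),t),\qquad X_{t_0,t_0}(x)=x,
\]
defines maps $X_{t_0,t}\colon\overline\Omega_{t_0}\to\overline\Omega_t$ for all $0\le t_0\le t<T$, with $X_{t_0,t}(\Omega_{t_0})\subset\Omega_t$. They are injective and smooth in all variables. They are holomorphic in $x$, because $F$ is. We abbreviate $X_t=X_{0,t}$.

\begin{proposition}[Conservation laws]\label{prop:cons}
For $0\le t_1<T$ and $h\in\Hol(\overline\Omega_{t_1})$, we have
\[
\int_{\Omega_{t_1}}h\dd A=\int_{\Omega_0}h\circ X_{t_1}\dd A .
\]
\end{proposition}

\begin{proof}
For $0\le t\le t_1$, the function $h_t=h\circ X_{t,t_1}\in\Hol(\overline\Omega_t)$ satisfies $\partial_th_t+Fh_t'=0$. Moreover, $u\cdot\nabla h_t=uh_t'$. The transport theorem, $\Div u=0$ and \eqref{eq:orth} give
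\[
\frac{\dd}{\dd t}\int_{\Omega_t}h_t\dd A=\int_{\Omega_t}(\partial_th_t+uh_t')\dd A=\int_{\Omega_t}(u-F)h_t'\dd A=0 .\qedhere
\]
\end{proof}

\subsection{Hyperbolic geometry of a drop}

Let $\Omega$ be a drop and let $f\colon\D\to\Omega$ be a Riemann map. Then $f\in\Hol(\overline\D)$, and $f'$ has no zero in $\overline\D$. The \emph{conformal radius} and the \emph{hyperbolic length element} of $\Omega$ are
\[
r(f(\zeta))=(1-|\zeta|^2)|f'(\zeta)|,\qquad \dd\ell=\frac{|\dd x|}{r(x)} .
\]
They do not depend on the choice of $f$. We denote the associated distance and diameter by $\dist_\Omega$ and $\diam_\Omega$. With this normalization, $\dist_\Omega(f(0),f(\zeta))=\operatorname{artanh}|\zeta|$.

The next lemma says that a long geodesic in a drop of given area has to pass through thin regions.

\begin{lemma}\label{lem:geodesic}
Let $|\Omega|=\pi R^2$, and let $\Gamma\subset\Omega$ be a hyperbolic geodesic segment of hyperbolic length $d$. Then
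\[
\int_\Gamma\frac{\dd\ell}{r}\ge\max\Big\{\frac{d^{3/2}}{\sqrt\pi R},\ \frac dR\Big\}.
\]
\end{lemma}

\begin{proof}
Every Riemann map satisfies $\pi|f'(0)|^2\le\int_\D|f'|^2\dd A=\pi R^2$. Hence $r\le R$ on $\Omega$, which gives the second lower bound.

For the first one, choose $f$ with $\Gamma\subset f((-1,1))$. The Fej\'er--Riesz inequality \cite[Theorem~3.13]{DurHp} states that
\[
\int_{-\rho}^{\rho}|f'(\xi)|^2\dd\xi\le\frac12\int_{\partial\D_\rho}|f'|^2\,|\dd\zeta|\qquad\text{for }0<\rho<1 .
\]
Integrating in $\rho$, we get $\int_{-1}^1(1-|\xi|)|f'(\xi)|^2\dd\xi\le\frac12\pi R^2$. Since $1-\xi^2\le2(1-|\xi|)$, it follows that
\[
\int_\Gamma r^2\dd\ell\le\int_{-1}^1(1-\xi^2)|f'(\xi)|^2\dd\xi\le\pi R^2 .
\]
We conclude by H\"older's inequality in the form $d^3\le\big(\int_\Gamma r^{-1}\dd\ell\big)^2\int_\Gamma r^2\dd\ell$.
\end{proof}

We return to the flow and write $r_t$ for the conformal radius of $\Omega_t$. The following computation is a version of Hadamard's variational formula.

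\begin{lemma}[Infinitesimal contraction]\label{lem:contraction}
For $0\le t_0\le t<T$ and $x\in\Omega_{t_0}$, we have
\[
\frac{\dd}{\dd t}\log\frac{|X_{t_0,t}'(x)|}{r_t(X_{t_0,t}(x))}\le-\frac{1}{2\,r_t(X_{t_0,t}(x))}.
\]
\end{lemma}

\begin{proof}
Let $x_t=X_{t_0,t}(x)$, and let $f_t\colon\D\to\Omega_t$ be the Riemann map with $f_t(0)=x_t$ and $f_t'(0)=r_t(x_t)>0$. By elliptic regularity for the Green function, $f_t(\zeta)$ is smooth in $(t,\zeta)$ up to $\partial\D$. The function $\partial_tf_t-F\circ f_t$ vanishes at $\zeta=0$, so
\[
q=\frac{\partial_tf_t-F\circ f_t}{\zeta f_t'}\in\Hol(\overline\D),\qquad q(0)=\frac{\dd}{\dd t}\log r_t(x_t)-F'(x_t).
\]
On $\partial\D$, we have $n=\zeta f_t'/|f_t'|$ and $\partial_tf_t\cdot n=V$. Thus \eqref{eq:F} gives
\[
\Re q=\frac{V-F\cdot n}{|f_t'|}=\frac{\sigma}{2|f_t'|}\ge\frac1{2|f_t'|}\qquad\text{on }\partial\D .
\]
The mean value property for $q$ and for $1/f_t'$ now implies
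\[
\Re q(0)\ge\frac1{2\pi}\int_0^{2\pi}\frac{\dd\theta}{2|f_t'(e^{i\theta})|}\ge\frac1{2|f_t'(0)|}=\frac1{2r_t(x_t)} .
\]
Since $\frac{\dd}{\dd t}\log|X_{t_0,t}'(x)|=\Re F'(x_t)$, the left-hand side of the claim equals $-\Re q(0)$.
\end{proof}

\subsection{Compactness for drops with a quadrature identity}

Let $f$ be holomorphic and injective on $\D$ with $\int_\D|f'|^2\dd A<\infty$. We call a finite positive measure $\nu$ with compact support in $\D$ a \emph{quadrature measure} for $f$ if
\begin{equation}\label{eq:quad}
\int_\D h\,|f'|^2\dd A=\int h\dd\nu\qquad\text{for all }h\in\Hol(\overline\D).
\end{equation}
It is classical that such an identity allows one to continue $f$ across $\partial\D$, cf.\ \cite{AS}. We need a version whose constants depend on nothing but the area and the support of $\nu$.

\begin{lemma}[Coefficient bounds]\label{lem:coeff}
Let $f=\sum_{k\ge0}a_k\zeta^k$ be a Riemann map of a drop of area $\pi R^2$. Suppose that $f$ has a quadrature measure supported in $\overline\D_\rho$, where $\rho=\tanh\delta$ and $\delta>0$. Then
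\begin{equation}\label{eq:coeff}
Re^{-8\delta}\le|a_1|\le R\qquad\text{and}\qquad|a_k|\le Re^{8\delta}(\tanh\delta)^{k-1}\quad\text{for all }k\ge2 .
\end{equation}
\end{lemma}

\begin{proof}
Taking $h=1$ in \eqref{eq:quad} shows that $\nu$ has mass $\pi R^2$. Next, take $h=2\log f'$ and pass to real parts. Jensen's inequality for the convex function $y\mapsto y\log y$ yields
\[
\int\log|f'|^2\dd\nu=\int_\D|f'|^2\log|f'|^2\dd A\ge\pi R^2\log R^2 .
\]
Hence $\max_{\overline\D_\rho}|f'|\ge R$. By Koebe's distortion theorem \cite[Theorem~2.5]{DurU},
\begin{equation}\label{eq:koebe}
\frac{1-|\zeta|}{(1+|\zeta|)^3}\le\frac{|f'(\zeta)|}{|f'(0)|}\le\frac{1+|\zeta|}{(1-|\zeta|)^3}\qquad\text{for }\zeta\in\D .
\end{equation}
Therefore,
\[
\min_{\overline\D_\rho}|f'|\ge\Big(\frac{1-\rho}{1+\rho}\Big)^4R=Re^{-8\delta}.
\]
This contains the lower bound for $|a_1|$. The upper bound was noted in the proof of Lemma~\ref{lem:geodesic}. Finally, take $h=\zeta^{k-1}/f'$ in \eqref{eq:quad}. Then
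\[
\pi\,\overline{a_k}=\int_\D\zeta^{k-1}\,\overline{f'}\dd A=\int\frac{\zeta^{k-1}}{f'}\dd\nu ,
\]
and the right-hand side has modulus at most $\pi Re^{8\delta}\rho^{k-1}$.
\end{proof}

Limits of maps satisfying \eqref{eq:coeff} belong, by Hurwitz's theorem, to the class
\[
\mathcal U=\{f : f\text{ is holomorphic in a neighborhood of }\overline\D\text{ and injective on }\D\}.
\]
The next lemma will identify such limits.

\begin{lemma}[Uniqueness]\label{lem:unique}
If $f,g\in\mathcal U$ have a common quadrature measure, then $g=\alpha f+b$ for some $\alpha,b\in\CC$ with $|\alpha|=1$.
\end{lemma}

\begin{proof}
Each of $f'$, $g'$ is the product of finitely many factors $\zeta-\zeta_j$ with $|\zeta_j|=1$ and a holomorphic function without zeros near $\overline\D$. Hence $h=\log(f'/g')$ is holomorphic in $\D$ and lies in $L^2(\D)$. Its Taylor polynomials converge to $h$ in $L^2(\D)$. By \eqref{eq:quad}, the integral of any polynomial against the bounded function $|f'|^2-|g'|^2$ vanishes. Passing to the limit and taking real parts, we get
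\[
\int_\D\big(|f'|^2-|g'|^2\big)\big(\log|f'|-\log|g'|\big)\dd A=0 .
\]
The integrand is nonnegative. Thus $|f'|=|g'|$, and $g'/f'$ is a constant of modulus one.
\end{proof}

The possible boundary singularities are familiar from Sakai's regularity theory \cite{Sak}. In the class $\mathcal U$, they can be described by an elementary argument.

\begin{lemma}[Boundary structure]\label{lem:boundary}
Let $f\in\mathcal U$. The zeros of $f'$ on $\partial\D$ are simple and finite in number, and each of them is mapped to an inward cusp of $f(\D)$. Only finitely many points have more than one preimage in $\partial\D$. Each of these has exactly two preimages, both regular, and the two inner normals are opposite.
\end{lemma}

\begin{proof}
Let $\zeta_1\in\partial\D$, and write $f=f(\zeta_1)+\eta^m$ with a local conformal coordinate $\eta$ vanishing at $\zeta_1$. The image under $\eta$ of the part of $\D$ near $\zeta_1$ contains small sectors of any opening less than $\pi$. Injectivity on $\D$ therefore forces $m\le2$, and $f$ maps this part of $\D$ onto a set with interior angle $m\pi$ at $f(\zeta_1)$. These sets are disjoint for different preimages of the same point. This proves everything except the finiteness of the set $N\subset\partial\D$ of preimages of double points.

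Suppose that $\zeta_1$ is an accumulation point of $N$. Along a suitable sequence in $N\setminus\{\zeta_1\}$ that converges to $\zeta_1$, the second preimages converge to some $\zeta_2$ with $f(\zeta_2)=f(\zeta_1)$. If $\zeta_2\ne\zeta_1$, then short arcs of $\partial\D$ around $\zeta_1$ and $\zeta_2$ are mapped to regular analytic arcs whose common points accumulate at $f(\zeta_1)$. So these arcs agree near $f(\zeta_1)$. If $\zeta_2=\zeta_1$, then $m=2$, and for the same reason the arcs $\eta(\partial\D)$ and $-\eta(\partial\D)$ agree near $0$. In both cases, $N$ contains a punctured neighborhood of $\zeta_1$ in $\partial\D$.

Thus the set of accumulation points of $N$ is open and closed in $\partial\D$. If it were nonempty, $\partial\D\setminus N$ would be finite. The curve $f|_{\partial\D}$ would then pass through all but finitely many of its points exactly twice, in opposite directions. This would give $\int_{\partial\D}\bar f\dd f=0$, whereas this integral equals $2i|f(\D)|$.
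\end{proof}

\section{Proof of the main results}

We begin with the estimate \eqref{eq:intro-ode}. Consider the continuous, decreasing function
\begin{equation}\label{eq:delta}
\delta(t)=\begin{cases}16\pi R^2/t^2&\text{for }0<t\le4R,\\[2pt] \pi\,e^{2-t/(2R)}&\text{for }t\ge4R.\end{cases}
\end{equation}

\begin{theorem}\label{thm:diam}
Let $(\Omega_t)_{0\le t<T}$ be a Stokes flow with surface tension $\sigma\ge1$ and area $\pi R^2$. Then
\[
\diam_{\Omega_t}X_t(\Omega_0)\le\delta(t)\qquad\text{for all }0<t<T .
\]
\end{theorem}

\begin{proof}
Fix distinct points $x,y\in\Omega_0$ and set $d(t)=\dist_{\Omega_t}(X_t(x),X_t(y))$. This function is positive, because $X_t$ is injective, and hence it is smooth. Given $t_0$, let $\Gamma\subset\Omega_{t_0}$ be the geodesic segment joining $X_{t_0}(x)$ and $X_{t_0}(y)$. For $t\ge t_0$, the curve $X_{t_0,t}(\Gamma)$ joins $X_t(x)$ and $X_t(y)$ in $\Omega_t$. Thus
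\[
d(t)\le\int_\Gamma\frac{|X_{t_0,t}'(z)|}{r_t(X_{t_0,t}(z))}\,|\dd z| ,
\]
with equality for $t=t_0$. We differentiate from the right at $t_0$ and use Lemmas~\ref{lem:contraction} and~\ref{lem:geodesic} to obtain
\[
d'(t_0)\le-\frac12\int_\Gamma\frac{\dd\ell}{r_{t_0}}\le-\max\Big\{\frac{d(t_0)^{3/2}}{2\sqrt\pi R},\ \frac{d(t_0)}{2R}\Big\}.
\]
The first bound says that $(d^{-1/2})'\ge1/(4\sqrt\pi R)$, so $d(t)\le16\pi R^2/t^2$. If $T>4R$, this gives $d(4R)\le\pi$. The second bound then yields $d(t)\le\pi e^{-(t-4R)/(2R)}$ for $t\ge4R$.
\end{proof}

\begin{remark}[Holes and higher dimensions]\label{rem:limits}
The connectedness of $\partial\Omega_t$ is essential for \eqref{eq:F}. If the drop has holes, each boundary component comes with its own constant of integration. The differences of these constants record the forces transmitted through the walls between the components, and the flow of $F$ may leave the drop. In $\R^3$, the space of conformal vector fields is finite-dimensional, and we know of no substitute for Proposition~\ref{prop:cons}.
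\end{remark}

We now derive the a priori estimates behind Theorem~\ref{thm:intro}. Part (ii) below rules out thin necks in quantitative form.

\begin{theorem}\label{thm:main}
Let $(\Omega_t)_{0\le t<T}$ be a Stokes flow with surface tension $\sigma\ge1$ and area $\pi R^2$. Fix $x_0\in\Omega_0$, and let $f_t=\sum_{k\ge0}a_k(t)\zeta^k$ be the Riemann map of $\Omega_t$ with
\[
f_t(0)=X_t(x_0)\qquad\text{and}\qquad f_t'(0)/X_t'(x_0)>0 .
\]
\begin{enumerate}[(i)]
\item For $0<t<T$, the coefficients $a_k(t)$ satisfy \eqref{eq:coeff} with $\delta=\delta(t)$.
\item For every $\varepsilon\in(0,1)$, there is $c>0$, depending only on $\varepsilon$, with the following property. If $\varepsilon R\le t<T$, then $\Omega_t$ contains a compact connected set $K$ such that $|\Omega_t\setminus K|\le\varepsilon R^2$ and the Euclidean distance from $K$ to $\partial\Omega_t$ is at least $cR$.
\item If $12R\le t<T$, then $\Omega_t$ is strictly convex and $\max_{\partial\Omega_t}|R\kappa-1|\le Ce^{-t/R}$ with an absolute constant $C$.
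\item If $T<\infty$, then the normalized maps
\[
\tilde f_t=\frac{|a_1(t)|}{a_1(t)}\big(f_t-a_0(t)\big)
\]
converge as $t\to T$, uniformly on a neighborhood of $\overline\D$, to some $f\in\mathcal U$. The limit satisfies $|f(\D)|=\pi R^2$ and \eqref{eq:coeff} with $\delta=\delta(T)$. If $T\ge12R$, then $f$ is an embedding of $\overline\D$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Let $\nu_t$ be the push-forward of Lebesgue measure on $\Omega_0$ under $f_t^{-1}\circ X_t$. Since $f_t(0)\in X_t(\Omega_0)$, Theorem~\ref{thm:diam} shows that $\nu_t$ is supported in the closed disc of radius $\tanh\delta(t)$. Proposition~\ref{prop:cons}, applied to $h\circ f_t^{-1}$, shows that $\nu_t$ is a quadrature measure for $f_t$. So Lemma~\ref{lem:coeff} applies.

\smallskip
(ii) For $t\ge\varepsilon R$, we have $\delta(t)\le16\pi/\varepsilon^2$. By (i), there is $M=M(\varepsilon)$ with $|f_t'|\le MR$ on $\D$ and $|f_t'(0)|\ge R/M$. Choose $\rho\in(0,1)$ with $\pi M^2(1-\rho^2)\le\varepsilon$, and set $K=f_t(\overline\D_\rho)$. Then $|\Omega_t\setminus K|\le\varepsilon R^2$. By \eqref{eq:koebe}, we have $r_t\ge(1-\rho)^2R/(4M)$ on $K$. By Koebe's one-quarter theorem, the distance of a point $x\in\Omega_t$ from $\partial\Omega_t$ is at least $r_t(x)/4$.

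\smallskip
(iii) We consider any power series $f=\sum_k a_k\zeta^k$ that satisfies \eqref{eq:coeff} with $\delta\le\frac1{15}$. This covers $f_t$ for $t\ge12R$, because $\delta(12R)=\pi e^{-4}<\frac1{15}$. Using $\tanh\delta\le\delta$ and $e^{16\delta}<3$, we get
\begin{equation}\label{eq:convex}
\sum_{k\ge2}k^2\frac{|a_k|}{|a_1|}\le3\sum_{k\ge2}k^2\delta^{k-1}=3\Big(\frac{1+\delta}{(1-\delta)^3}-1\Big)\le3\Big(\frac{450}{343}-1\Big)<1 .
\end{equation}
It follows that $|f'-a_1|<|a_1|/2$ on $\overline\D$, so $f$ is an embedding of $\overline\D$. It also follows that
\[
|\zeta f''|\le\sum_{k\ge2}k(k-1)|a_k|<|a_1|-\sum_{k\ge2}k|a_k|\le|f'|\qquad\text{on }\partial\D .
\]
Hence the curvature $\kappa=|f'|^{-1}\Re(1+\zeta f''/f')$ of the boundary is positive.

To obtain the rate, we compare $f=f_t$ with the M\"obius transformation
\[
m(\zeta)=a_0+\frac{a_1\zeta}{1-b\zeta},\qquad b=\frac{a_2}{a_1},\qquad|b|\le3\delta\le\frac15 .
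\]
We have $f-m=\sum_{k\ge3}(a_k-a_1b^{k-1})\zeta^k$, and the $k$-th coefficient has modulus at most $2R(3\delta)^{k-1}$. Thus $\|f-m\|_{C^2(\overline\D)}\le CR\delta^2$. On $\overline\D$, both $|f'|$ and $|m'|$ lie between $R/C$ and $CR$, and $|f''|,|m''|\le CR$. Comparing areas, we see that the radius of the disc $m(\D)$ differs from $R$ by at most $CR\delta^2$. Comparing curvatures, we conclude that $|R\kappa-1|\le C\delta(t)^2=C\pi^2e^4e^{-t/R}$.

\smallskip
(iv) We first show that $\nu_t$ converges. For $0\le t_0\le t<T$, set
\[
\varphi_{t_0,t}=f_t^{-1}\circ X_{t_0,t}\circ f_{t_0}\colon\D\to\D .
\]
These maps are holomorphic and injective, they fix the origin, and $\varphi_{t_0,t}'(0)>0$ by our normalization. Moreover, $\varphi_{0,t}=\varphi_{t_0,t}\circ\varphi_{0,t_0}$. By the Schwarz lemma, $\varphi_{0,t}'(0)$ is nonincreasing in $t$, so it has a limit $\beta\ge0$ as $t\to T$.

If $\beta=0$, then $\varphi_{0,t}\to0$ locally uniformly by \eqref{eq:koebe}. If $\beta>0$, then $\varphi_{t_0,t}'(0)\to1$ as $t_0\to T$, uniformly in $t\in[t_0,T)$. By Montel's theorem and the equality case of the Schwarz lemma, $\varphi_{t_0,t}$ then tends to the identity locally uniformly, again uniformly in $t$. Since $|\varphi_{0,t_0}(\zeta)|\le|\zeta|$, the values $\varphi_{0,t}(\zeta)$ satisfy the Cauchy criterion as $t\to T$. In either case, $\varphi_{0,t}$ converges pointwise on $\D$. Now $\nu_t$ is the push-forward of $|f_0'|^2\dd A$ under $\varphi_{0,t}$. By dominated convergence, $\nu_t$ converges weakly to a measure $\nu_T$, which is supported in the closed disc of radius $\tanh\delta(T)$.

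By (i), the maps $\tilde f_t$ with $t\ge T/2$ extend to a locally bounded family of holomorphic functions on the disc of radius $\coth\delta(T/2)>1$. Let $f$ be a locally uniform limit along a sequence $t_j\to T$. Then $f$ satisfies \eqref{eq:coeff} with $\delta=\delta(T)$. In particular, $f(0)=0$ and $f'(0)>0$, so $f\in\mathcal U$ by Hurwitz's theorem. Passing to the limit in \eqref{eq:quad}, we see that $\nu_T$ is a quadrature measure for $f$ and that $|f(\D)|=\pi R^2$. By Lemma~\ref{lem:unique} and the normalization at the origin, $f$ does not depend on the sequence. Hence $\tilde f_t\to f$ as $t\to T$. If $T\ge12R$, then \eqref{eq:convex} applies to $f$, so $f$ is an embedding of $\overline\D$.
\end{proof}

\begin{remark}[Ancient solutions]
Since the constant in Theorem~\ref{thm:main}(iii) is absolute, we may let the initial time tend to $-\infty$. Therefore, a Stokes flow with surface tension $\sigma\ge1$ that is defined for all negative times consists of discs.
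\end{remark}

It remains to deduce Theorem~\ref{thm:intro}.

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
If $T=\infty$, then alternative (i) holds by Theorem~\ref{thm:main}(iii). Let $T<\infty$, and let $f\in\mathcal U$ be the limit from Theorem~\ref{thm:main}(iv).

Suppose that $f$ is an embedding of $\overline\D$. Then $f(\D)$ is a drop, and the drops $\tilde f_t(\D)$, which are congruent to $\Omega_t$, converge to it smoothly. By Proposition~\ref{prop:lwp}, there is $t_*>0$ such that, for all $t_0$ close to $T$, the solution starting from $\Omega_{t_0}$ exists on $[t_0,t_0+t_*]$. On the common time interval, it agrees with the given solution up to rigid motions. For $t_0>T-t_*$, this contradicts maximality.

Hence $f$ is not an embedding of $\overline\D$, and Theorem~\ref{thm:main}(iv) gives $T<12R$. Since $f$ is injective on $\D$, the sets $f(\D)$ and $f(\partial\D)$ are disjoint. So either $f'$ has a zero on $\partial\D$, or $f|_{\partial\D}$ has a double point. Lemma~\ref{lem:boundary} now yields alternative (ii).
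\end{proof}

\section*{AI declaration}
The arguments and the text of this manuscript were produced by an AI system.

\end{document}
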